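\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cyl}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{Sharp Transition Rates and Periodic Measures of Metastable Stochastic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
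\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the mean transition time between two stable periodic solutions of a time periodic stochastic differential equation with small noise. We also determine the masses which the periodic measure gives to these solutions. The dimension is arbitrary, the drift need not be a gradient and the noise may be multiplicative. We assume that the barrier is lowest on a hyperbolic periodic solution with one unstable direction. We do not assume that the quasipotential is smooth there, nor that the optimal path is unique or non-degenerate. The rate is a finite dimensional Laplace integral. Its non-degenerate cases prove the $\e^{1/2}$ law predicted for periodically driven escape and the Eyring--Kramers formula conjectured by Bouchet and Reygner for irreversible diffusions. The result applies to the stochastic resonance model of Benzi, Parisi, Sutera and Vulpiani at every frequency and every subthreshold amplitude.
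\end{abstract}

\section{Introduction}

The long time statistics of a system under periodic forcing and noise are described by a periodic measure (Feng and Zhao \cite{FZ}). For weakly dissipative stochastic differential equations (SDEs) it exists and is geometrically ergodic \cite{FZZ1}. Feng, Liu and Zhao \cite{FLZ} proved that the Euler--Maruyama scheme approximates its average with order one, and stable noise has recently been treated in \cite{LZ}. A main motivation for this work is the ice-age model of Benzi, Parisi, Sutera and Vulpiani \cite{BPSV}, a periodically forced double well with small noise. There one wants to know how long the system stays in each state, and what mass the periodic measure gives to it. The first quantity solves a periodic parabolic equation \cite{FZZ2} and the second is simulated in \cite{FLZ}, in both cases at a fixed noise level. In this paper we find the exact asymptotics of both as the noise tends to zero.

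We consider the SDE on $\R^d$
\begin{equation}\label{sde}
dX_t=b(t,X_t)\,dt+\sqrt\e\,\sigma(t,X_t)\,dW_t,
\end{equation}
with coefficients of period $\tau$ in $t$. Autonomous equations are included. Suppose that $\dot x=b(t,x)$ has two stable periodic solutions $x_\pm$, and that the cheapest way out of the basin of $x_-$ leads to a saddle type periodic solution $x_*$. Let $T$ be the time needed to go from $x_-$ to a neighbourhood of $x_+$. Freidlin--Wentzell theory \cite{FW} gives $\e\log\E T\to S$, the height of the barrier. This leaves a factor $e^{o(1/\e)}$ undetermined. When the two barriers are equal, it does not even give the limit of the periodic measure.

For reversible equations the missing factor is given by the Eyring--Kramers formula \cite{BEGK,HKN}. The formula has been proved for irreversible autonomous equations that have a Gibbs stationary state \cite{LMS,LS,LPM,BLM}, and exit times have been found when the drift has a smooth orthogonal decomposition \cite{LMN}. For general drifts there are formal derivations by Maier and Stein \cite{MS97} and by Bouchet and Reygner \cite{BR}. Under periodic forcing, formal arguments predict a rate of order $\e^{1/2}e^{-S/\e}$ \cite{SDG,LRH,MS01}. The closest rigorous results concern one space dimension. Berglund and Gentz \cite{BG} found the law of the phase at which an unstable periodic orbit is crossed, but not the prefactor of the rate. Berglund \cite{Ber} obtained an Eyring--Kramers law for slowly oscillating potentials. To our knowledge, neither the prediction for a fixed period nor the general irreversible formula has been proved.

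The obstacle is that the stationary or periodic density is unknown, and its exponent, the quasipotential $V$, is typically not smooth near $x_*$ \cite{GT,MS97}. We avoid this by never expanding the density at $x_*$. Near $x_*$ we use the cost $U$ of leaving the basin, which is always smooth there, and we match the two expansions at a fixed positive distance from $x_*$. Our main result, Theorem \ref{main}, is that $\E T=(1+o(1))/\Gamma_\e$, where
\begin{equation}\label{rate}
\Gamma_\e=\frac{1}{2\pi\tau\,(2\pi\e)^{(d-1)/2}}\int_0^\tau\!\!\int_{\R^d}\psi\,k_V\,k_U\,e^{-(V+U)/\e}\,dx\,dt .
\end{equation}
Here $k_V$ and $k_U$ are given by ordinary differential equations along optimal paths, and $\psi$ is a cut-off which counts each optimal path once. The law of $\Gamma_\e T$ is asymptotically exponential, and the periodic measure has the weights of a two-state chain with these rates (Theorem \ref{measure}). No assumption is made on the set of optimal paths. When it is non-degenerate, Laplace's method gives the $\e^{1/2}$ law (Corollary \ref{nondeg}) and the Bouchet--Reygner formula (Corollary \ref{BRcor}).

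Several ingredients have earlier sources. Writing a rate as density times committor is the viewpoint of transition path theory \cite{EV}. Error function approximations of the committor are used in \cite{BEGK,LPM,BLM}. Regularity of $V$ along minimisers, and sharp estimates where it is regular, go back to \cite{DD,Day,Sheu,FJ}. Lemma \ref{laplace} is a half-line version of Laplace's method on path space \cite{BA}. Throughout, $\tau$ is fixed as $\e\to0$. We do not treat periods that grow exponentially in $1/\e$, for which see \cite{HIP}.

Section 2 contains the assumptions and the large deviation estimates. Section 3 gives the committor near $x_*$, and Section 4 the law of the solution near the optimal paths. They are combined in Section 5. Section 6 treats the climate model.

\section{Preliminary results and notation}

\subsection{Assumptions}

We work on the cylinder $\Cyl=(\R/\tau\Z)\times\R^d$, with points $z=(t,x)$, and identify a path with its graph in $\Cyl$. The symbol $\nabla$ refers to $x$. Put $a=\sigma\sigma^T$, $|p|_a^2=p\cdot ap$, $a:M=\operatorname{tr}(aM)$, and
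\[
D=\partial_t+b\cdot\nabla,\qquad \cL=D+\tfrac\e2\,a:\nabla^2 .
\]

\medskip\noindent{\bf Condition (1)} {\it The functions $b$ and $\sigma$ are $C^\infty$ and $\tau$-periodic in $t$. The matrix $a$ is bounded and is positive definite at every point. There are $\beta,C>0$ with $x\cdot b(t,x)\le C-\beta|x|^2$.}

\medskip\noindent{\bf Condition (2)} {\it The equation $\dot x=b(t,x)$ has two linearly stable $\tau$-periodic solutions $x_-$ and $x_+$. The union of their basins $\cB_-$ and $\cB_+$ is dense in $\Cyl$.}

\medskip
By Condition (1), $\E|X_t|^2\le|X_0|^2+C$ for $\e\le1$ and a deterministic initial value. By Harris' theorem the chain $(X_{t+i\tau})_i$ is geometrically ergodic. Its invariant law $\rho^\e_t$ is the periodic measure (cf.\ \cite{FZZ1}).

The action of a path is $I(\gamma)=\frac12\int|\dot\gamma-b(t,\gamma)|^2_{a^{-1}}dt$. Define
\begin{align*}
V(t,x)&=\inf\{I(\gamma):\ \gamma(s)-x_-(s)\to0\text{ as }s\to-\infty,\ \gamma\text{ ends at }(t,x)\},\\
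U(t,x)&=\inf\{I(\gamma):\ \gamma\text{ starts at }(t,x)\text{ and ends outside }\cB_-\},
\end{align*}
and $S=\min_{\partial\cB_-}V$. Both functions are continuous. The function $V$ has compact sublevel sets and vanishes only on $x_-$, while $U>0$ exactly on $\cB_-$. Moreover $S>0$, $V+U\ge S$ and $\{V<S\}\subset\cB_-$.

\medskip\noindent{\bf Condition (3)} {\it The minimum of $V$ on $\partial\cB_-$ is attained only on one $\tau$-periodic solution $x_*$. It is hyperbolic, with exactly one Floquet multiplier outside the unit circle. One branch of its unstable manifold lies in $\cB_-$ and the other in $\cB_+$.}

\medskip
An \emph{instanton} is a path on $\R$ of action $S$ which is asymptotic to $x_-$ at $-\infty$ and to $x_*$ at $+\infty$.

A minimiser $\varphi$ of the action and its momentum $p=a^{-1}(\dot\varphi-b)$ solve Hamilton's equations for $H=b\cdot p+\frac12|p|_a^2$. Along such a solution put $J_{ij}=\partial_{p_i}\partial_{x_j}H$ and $G=\partial_x^2H$. Note that $G=O(|p|)$ for bounded $p$. Wherever $V$ and $U$ are smooth in $\cB_-$,
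\begin{equation}\label{HJ}
DV+\tfrac12|\nabla V|_a^2=0,\qquad DU-\tfrac12|\nabla U|_a^2=0 .
\end{equation}
Along the corresponding minimisers, $\nabla^2V$ and $-\nabla^2U$ solve the Riccati equation
\begin{equation}\label{ric}
\dot M=-G-J^TM-MJ-MaM .
\end{equation}

Fix $r_0>0$ so small that the tubes $B_\pm=\{|x-x_\pm(t)|\le r_0\}$ lie in $\cB_\pm$. Let $T$ be the first time at which $(t,X_t)\in B_+$. In the proofs we rescale time so that $\tau=1$.

\subsection{Some large deviation estimates}

Let $r>0$ be an auxiliary small radius. A \emph{visit} is an integer time $i$ with $|X_i-x_-(0)|\le r$. The \emph{committor} is
\[
q(t,x)=\PP_{t,x}\big(\text{there is no visit in }(t,T]\big).
\]
We use two time scales,
\[
m=\lceil1/\e\rceil,\qquad n=\lceil e^{S/(2\e)}\rceil .
\]
The constants $C,c,\eta>0$ may change from line to line, but do not depend on $\e$ or $r$. The symbol $o(1)$ refers to $\e\to0$ with $r$ fixed. We use the following standard facts (\cite{FW}, Chapters 4 and 5).

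\begin{itemize}
\item[(F1)] On a bounded time interval, the solution stopped on leaving a compact set satisfies the large deviation principle with rate $I$, uniformly in the starting point.
\item[(F2)] Given $r$, $\Lambda>0$ and a compact $\cC\subset\cB_-$, there is an $L$ with the following property. From any point of $\cC$, the probability of staying in $\cC$ for a time $L$ without a visit is at most $e^{-\Lambda/\e}$ for small $\e$.
\item[(F3)] A path starting at a visit can be continued backwards to $x_-$ with action at most $Cr^2$, within distance $Cr$ of $x_-$.
\end{itemize}

\begin{lemma}\label{compact}
Let $z_i\to z$ with $V(z)<S$, and let $\gamma_i$ be paths from $x_-$ to $z_i$ with $I(\gamma_i)\to V(z)$. Then a subsequence converges to a minimiser for $V(z)$, uniformly on the whole half-line.
\end{lemma}

\begin{proof}
For large $i$ the paths lie in a compact set $\{V\le v\}\subset\cB_-$, and they are equicontinuous. So a subsequence converges locally uniformly to a path $\varphi$ with $I(\varphi)\le V(z)$. A path of finite action in a compact subset of $\cB_-$ is asymptotic to $x_-$ at $-\infty$. Hence $\varphi$ is a minimiser. By lower semicontinuity, the action of $\gamma_i$ on $(-\infty,-R]$ is small when $R$ and then $i$ are large. So $V$ is small along this part of $\gamma_i$, which therefore stays near $x_-$.
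\end{proof}

\begin{lemma}\label{LD}
For small $r$ and small $\e$ the following hold.
\begin{itemize}
\item[(i)] $q\le e^{-(U-o(1))/\e}$, uniformly on compact subsets of $\cB_-$.
\item[(ii)] Let $0<v<S$. Starting from a visit, the probability of reaching $\{V=v\}$ before the next visit is at most $e^{-(v-Cr^2-o(1))/\e}$.
\item[(iii)] Start from a visit at time $0$. Then $\PP(T\le n+1)\to0$, and $\PP(i\text{ is a visit})\to1$ uniformly for $m\le i\le n$. For each $\delta>0$ there is $\eta>0$ such that, if $r$ is small,
\[
\PP\Big(\sup_{i\le s\le i+1}|X_s-x_-(s)|>\delta\Big)\le e^{-\eta/\e},\qquad 0\le i\le n .
\]
\item[(iv)] From any $(t,x)$, the mean time until the next visit or $T$, whichever comes first, is at most $e^{S/(4\e)}(1+|x|^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\eta>0$. To reach $B_+$, the path must leave the compact set $\{U\ge\eta,\ |x|\le R\}\subset\cB_-$. If $R$ is large, doing so from $z$ costs at least $U(z)-\eta$. By (F2) only a bounded time interval matters, and (F1) applies.

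(ii) Argue in the same way with the set $\{V\le v\}$, and use (F3).

(iii) Sum (ii) over the integer times. The process leaves $\cC=\{V\le3S/4\}$ before time $n+1$ with probability at most $e^{-S/(5\e)}$. This proves the first claim. The noiseless flow takes $\cC$ to within $r/2$ of $x_-$ in a fixed time, which proves the second. For the third, by (F2) we may assume that there is a visit in $[i-L,i]$. Apply (ii) from the last visit before the deviation, with $v>0$ so small that $\{V\le v\}$ lies within $\delta$ of $x_-$.

(iv) By Condition (1), the mean time to reach a fixed large ball at an integer time is at most $C(1+|x|^2)$. By Condition (2) and compactness, from each point of this ball there is a path of action less than $S/10$ and bounded duration which enters the interior of $B_+$ or comes within $r/2$ of $x_-$ at an integer time. By (F1), each attempt from the ball succeeds with probability at least $e^{-S/(5\e)}$. Sum over the attempts.
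\end{proof}

\section{Estimates near the unstable periodic solution}

\begin{lemma}\label{zeta}
Near $x_*$ there are smooth functions $\zeta$ and $\zeta_1$ on $\Cyl$, with $\nabla\zeta\ne0$, such that $\cB_\pm$ coincides locally with $\{\pm\zeta>0\}$ and
\begin{equation}\label{zeq}
D\zeta=\tfrac12\zeta|\nabla\zeta|_a^2,\qquad
\tilde D\zeta_1-\tfrac12|\nabla\zeta|_a^2\,\zeta_1+\tfrac12a:\nabla^2\zeta=0 .
\end{equation}
Here $\tilde D=D-\zeta\,a\nabla\zeta\cdot\nabla$, and $x_*$ is a linearly stable periodic orbit of $\tilde D$.
\end{lemma}

\begin{proof}
The Hamiltonian system linearised at $(x_*,0)$ is $\dot\xi=J\xi+a\pi$, $\dot\pi=-J^T\pi$, where $J=\nabla b(t,x_*)$. It is hyperbolic. Up to a constant, the second equation has one solution $\pi_0$ which decays at $+\infty$. Since $(\pi_0\cdot\xi)^{\textstyle\cdot}=\pi_0\cdot a\pi$, the $d$-dimensional stable space is the graph
\[
\pi=-\pi_0\,\frac{\pi_0\cdot\xi}{\int_t^\infty|\pi_0|_a^2\,ds}.
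\]
The local stable manifold is Lagrangian. So it is a graph $p=-\nabla U_0(t,x)$, where $U_0$ is smooth and periodic, vanishes on $x_*$, and solves the second equation in \eqref{HJ}.

This manifold contains the local stable hypersurface of $\dot x=b$, with $p=0$. Hence $U_0$ and $\nabla U_0$ vanish on that hypersurface. The displayed formula shows that the normal second derivative of $U_0$ is positive. By Condition (3) the hypersurface is two-sided. Therefore $U_0=\zeta^2/2$ with $\zeta$ smooth and $\nabla\zeta\neq0$, and the first equation in \eqref{zeq} follows.

An orbit starting near $x_*$ with $\zeta\ne0$ follows one of the two unstable branches. So the sign of $\zeta$ can be chosen as stated. The field $\tilde D$ is the projection of the Hamiltonian field on the stable manifold, so $x_*$ is linearly stable for it. Finally put
\[
\zeta_1=\frac12\int_0^\infty\exp\Big(-\frac12\int_0^s|\nabla\zeta|_a^2\,du\Big)\,a:\nabla^2\zeta\;ds ,
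\]
where the integrals are taken along the flow of $\tilde D$. The derivatives of this flow are bounded and $|\nabla\zeta|_a\ge c$. So $\zeta_1$ is smooth, and it solves the second equation.
\end{proof}

On the side $\zeta<0$ define
\[
k_U=|\zeta|^{-1}e^{-\zeta\zeta_1}.
\]
By \eqref{zeq}, $\tilde D\log k_U=\frac12a:\nabla^2U_0$, and $|\zeta|k_U\to1$ at $x_*$. These two properties determine $k_U$.

\begin{proposition}\label{committor}
There is a neighbourhood $\cO_*$ of $x_*$, independent of $r$, such that $U=\zeta^2/2$ on $\cO_*\cap\cB_-$ and
\begin{equation}\label{qsharp}
q=(1+o(1))\sqrt{\frac\e{2\pi}}\;k_U\,e^{-U/\e}
\end{equation}
uniformly on compact subsets of $\cO_*\cap\cB_-$.
\end{proposition}

\begin{proof}
Let $w$ be the stable Floquet component of $x-x_*(t)$. Choose a periodic positive quadratic form $\Lambda$ in $w$ which decreases strictly under the linearised flow. For small $\delta_0$, the box $Q=\{|\zeta|<\delta_0,\ \Lambda<\delta_0^2\}$ has closure disjoint from $B_\pm$, and on it
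\[
D\Lambda\le-c\Lambda+C\delta_0^3,\qquad \cL\zeta^2\ge c\e .
\]
Its faces $\Sigma_\pm=\{\zeta=\pm\delta_0\}\cap\overline Q$ are compact subsets of $\cB_\pm$. We consider starting points with $\Lambda\le\delta_0^2/4$.

Along any path in $Q$, equation \eqref{HJ} shows that $U_0$ decreases by at most the action spent. Equality holds along $\tilde D$. A path which leaves $Q$ through $\{\Lambda=\delta_0^2\}$, or passes through $\Sigma_-$ and then leaves $\cB_-$, has action at least some $c>0$. Hence $U=U_0$ near $x_*$ on the side $\zeta<0$.

Let $\theta$ be the exit time of the process from $Q$. The bound on $\cL\zeta^2$ gives $\E(\theta-t)\le C/\e$. For small $\gamma>0$ we have $\cL e^{\gamma\Lambda/\e}\le0$ where $\Lambda\ge\delta_0^2/4$, and $\cL e^{\gamma\Lambda/\e}\le C\e^{-1}e^{\gamma\delta_0^2/(4\e)}$ elsewhere. By Dynkin's formula, the probability of leaving through $\{\Lambda=\delta_0^2\}$ is at most $e^{-c/\e}$.

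Let $\Phi$ be the standard normal distribution function. For any smooth $g$,
\[
\cL\,\Phi(g/\sqrt\e)=\e^{-1/2}\,\Phi'(g/\sqrt\e)\Big[Dg+\tfrac\e2a:\nabla^2g-\tfrac12g|\nabla g|_a^2\Big].
\]
Take $g_\pm=\zeta+\e\zeta_1\pm\kappa\e^2$ and $q_\pm=\Phi(g_\pm/\sqrt\e)$. By \eqref{zeq} the bracket equals $\e^2(\mp\frac\kappa2|\nabla\zeta|_a^2+O(1))$, where the $O(1)$ term is uniform for $\kappa\e\le1$. So for a large fixed $\kappa$ we have $\cL q_+\le0\le\cL q_-$ in $Q$. Also $q_+/q_-=1+O(\e)$.

On $\Sigma_+$, each of $q,q_+,q_-$ is $1-o(1)$. On $\Sigma_-$ each is at most $e^{-c/\e}$, by Lemma \ref{LD}(i). Let $P_+$ be the probability of leaving $Q$ through $\Sigma_+$. Optional stopping at $\theta$ gives
\[
q=(1+o(1))P_++O(e^{-c/\e}),\qquad q_--O(e^{-c/\e})\le P_+\le(1+o(1))q_+ .
\]
Choose $\cO_*$ so small that $\zeta^2<c$ on it. Then $e^{-c/\e}=o(q_-)$ there, and so $q=(1+o(1))q_+$. Now \eqref{qsharp} follows from $\Phi(u)\sim\Phi'(u)/|u|$ as $u\to-\infty$.
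\end{proof}

\section{The law of the solution near the instantons}

\subsection{Regularity of the quasipotential}

Put $\cM=\{z\in\cB_-:\ V(z)+U(z)=S\}$. Every instanton lies in $\cM$. A nearly optimal path from $x_-$ to $\partial\cB_-$ crosses each level $\{V=v\}$, $0<v<S$. So by compactness $\cM$ meets all these levels.

\begin{lemma}\label{regular}
There are $v_0<S$ and an open set $\cO$ with
\[
\cM\cap\{V>v_0\}\subset\cO\subset\cO_*\cap\{v_0<V<S\}
\]
and with the following properties.
\begin{itemize}
\item[(i)] Each point of $\cM\cap\cO$ lies on exactly one instanton, which follows $\tilde D$ from that point on.
\item[(ii)] Each $z\in\cO$ has a unique minimiser $\varphi_z$ for $V(z)$. It depends continuously on $z$ in the uniform norm. Near each point of $\varphi_z$ the function $V$ is smooth, and the momentum is $\nabla V$.
\item[(iii)] As $s\to-\infty$, $\varphi_z-x_-$ and the momentum tend to zero exponentially, locally uniformly in $z$. The Hessian $\nabla^2V$ is positive definite on $x_-$.
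\end{itemize}
\end{lemma}

\begin{proof}
The set $\{V+U=S\}\cap\overline{\cB_-}$ is compact. By Condition (3), $V=S$ on this set only along $x_*$. So $\cM\cap\{V>v_0\}\subset\cO_*$ for some $v_0<S$.

Let $z$ be a point of $\cM\cap\{V>v_0\}$. Take any minimiser for $V(z)$, which exists by Lemma \ref{compact}, and continue it along $\tilde D$. The resulting path has action $V(z)+U(z)=S$, so it is an instanton. In particular it is an extremal on all of $\R$. Its momentum at $z$ is therefore $-\nabla U(z)$, and this determines it. This proves (i) and the uniqueness of $\varphi_z$ at these points.

The orbit $(x_-,0)$ is hyperbolic for the Hamiltonian system. Its unstable space is the graph $\xi=\bar R(t)\pi$. Here $\bar R$ is the periodic solution of $\dot{\bar R}=J\bar R+\bar RJ^T+a$, and it is positive definite. Minimisers lie on the unstable manifold $\mathcal W$ of this orbit. Those ending near $x_-$ stay near it and so lie on the local part of $\mathcal W$. That part is thus the graph of $\nabla V$, and $\nabla^2V=\bar R^{-1}$ on $x_-$.

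The path $\varphi_z$ remains minimising beyond $z$. By Jacobi's necessary condition, no non-zero Jacobi field tangent to $\mathcal W$ has vanishing $x$-component at or before $z$. So the sheet of $\mathcal W$ through $\varphi_z$ is a smooth graph over $x$ along all of $\varphi_z$. By Lemma \ref{compact}, minimisers for points near $z$ are uniformly close to $\varphi_z$. By Hamilton's equations so are their momenta. Hence they lie on the same sheet. They are therefore unique, and the sheet is the graph of $\nabla V$. The same argument applies at the earlier points of these minimisers. This proves (ii) and (iii) in a neighbourhood of $z$. Let $\cO$ be the union of such neighbourhoods.
\end{proof}

For $z=(t,x)\in\cO$ put $M(s)=\nabla^2V(s,\varphi_z(s))$ and
\begin{equation}\label{Fdef}
F=\operatorname{tr}J+\tfrac12a:M=\operatorname{div}b+\sum_{i,j}\partial_ia_{ij}\,\partial_jV+\tfrac12a:\nabla^2V .
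\end{equation}
Define
\begin{equation}\label{kV}
k_V(z)=\lim_{s\to-\infty}\sqrt{\det M(s)}\,\exp\Big(-\int_s^tF(u,\varphi_z(u))\,du\Big).
\end{equation}
The next proof shows that this limit exists and is positive and continuous in $z$.

\subsection{Laplace asymptotics on a half-line}

\begin{lemma}\label{laplace}
Let $z=(t,x_z)\in\cO$ with $0\le t\le1$, and let $\varphi=\varphi_z$. Let $\Psi$ be smooth near $x_z$, with $\nabla(V+\Psi)=0$ and $N_0=\nabla^2(V+\Psi)>0$ at $z$. Let $f$ be continuous, and put
\[
\cT_\delta=\{|X_s-\varphi(s)|<\delta\text{ for }-m\le s\le t\}.
\]
If $\delta$ is small, and $r$ is small in terms of $\delta$, then uniformly in $x$
\[
\E_{-m,x}\big[f(X_t)e^{-\Psi(X_t)/\e};\cT_\delta\big]
=\big(P_\e(x)f(x_z)+o(1)\big)\frac{k_V(z)}{\sqrt{\det N_0}}\,e^{-(V+\Psi)(z)/\e}.
\]
Here $0\le P_\e\le1$, and $P_\e(x)\to1$ uniformly for $|x-x_-(0)|\le r$. All this is uniform over compact families of data $(z,\Psi,f)$.
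\end{lemma}

\begin{proof}
\emph{Step 1: a Riccati equation.} The matrix $J_M=J+aM$ is the linearisation of $\dot x=b+a\nabla V$ along $\varphi$. The orbit $x_-$ is linearly repelling for this equation. So the transition matrix of $J_M$ decays exponentially backwards in time. Hence the solution of
\[
\dot R=J_MR+RJ_M^T-a,\qquad R(t)=N_0^{-1},
\]
is bounded and uniformly positive definite on $(-\infty,t]$. Put $N=R^{-1}$ and $K=N-M$. A direct calculation shows that $-K$ solves \eqref{ric}, that $K(t)=\nabla^2\Psi(x_z)$, and that
\[
(\log\det N)^{\textstyle\cdot}=a:K-2F .
\]
For very negative $s$, $M$ is uniformly positive definite. There $M^{-1}$ solves the equation for $R$ with the additional term $M^{-1}GM^{-1}$, which is exponentially small. Hence $R-M^{-1}$, and so $K$, tends to zero exponentially. It follows that the limit \eqref{kV} exists, locally uniformly in $z$, and that
\begin{equation}\label{detid}
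\exp\Big(-\frac12\int_{-\infty}^ta(s,\varphi):K\,ds\Big)=\frac{k_V(z)}{\sqrt{\det N_0}} .
\end{equation}
Fix $c_1>0$, as small as required below, such that $|p(s)|+|K(s)|\le Ce^{2c_1s}$.

\emph{Step 2: change of measure.} With $\xi=x-\varphi(s)$, put
\[
\Theta(s,x)=\Psi(x_z)+\frac12\int_s^t|p|_a^2\,du-p(s)\cdot\xi+\frac12\,\xi\cdot K(s)\xi .
\]
Then $\Theta(t,\cdot)$ is the second order Taylor polynomial of $\Psi$. For $|\xi|\le\delta$ we have $\Theta(-m,x)=(V+\Psi)(z)+o(\e)$. Let
\[
\mathcal R=D\Theta-\tfrac12|\nabla\Theta|_a^2=\partial_s\Theta-H(s,\varphi+\xi,p-K\xi).
\]
Its Taylor terms of orders $0,1,2$ in $\xi$ vanish, by Hamilton's equations and \eqref{ric}. Since $H$ vanishes at zero momentum, $|\mathcal R|\le Ce^{2c_1s}|\xi|^3$.

The function $u=e^{-\Theta/\e}$ satisfies $\cL u/u=-\mathcal R/\e-\frac12a:K$. Let $\tilde\PP$ be the law under which $X$ has drift $b-a\nabla\Theta$ until it leaves the tube. Write $Z=X-\varphi$. By Girsanov's theorem, the expectation in the lemma equals
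\begin{equation}\label{gir}
u(-m,x)\,\tilde\E\Big[f(X_t)\exp\Big(-\frac12\int_{-m}^ta(s,X_s):K\,ds+\Xi\Big);\cT_\delta\Big],
\end{equation}
where
\begin{equation}\label{Xi}
|\Xi|\le C\,\mathcal Z\sup_{s}e^{c_1s}|Z_s|,\qquad
\mathcal Z=\frac1\e\Big(|Z_t|^2+\int_{-m}^te^{c_1s}|Z_s|^2ds\Big).
\end{equation}

\emph{Step 3: the limit.} Under $\tilde\PP$, the drift of $Z$ is $(J-aK)Z+O(|Z|^2)$. As $s\to-\infty$, $J-aK$ approaches $\nabla b(s,x_-(s))$. So this linear system is uniformly exponentially stable on $(-\infty,t]$. It therefore has a quadratic Lyapunov function $\Lambda_s$, comparable with $|Z_s|^2$. For small $\delta$, inside the tube $\Lambda$ has drift at most $-c_0\Lambda+C\e$ and quadratic variation at most $C\e\Lambda\,ds$.

Let $\gamma(s)=\gamma_0e^{c_1s}$, with $c_1\le c_0/4$ and $\gamma_0$ small. By It\^o's formula,
\[
\exp\Big(\frac{\gamma(s)\Lambda_s}\e+\frac{c_0}{2\e}\int_{-m}^s\gamma\Lambda\,du-C\int_{-m}^s\gamma\,du\Big)
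\]
is a supermartingale up to the exit from the tube. Its initial value is $1+o(1)$. This has two consequences.
\begin{itemize}
\item $\tilde\E[e^{c\mathcal Z};\cT_\delta]\le C$, with $c$ independent of $\delta$.
\item By the maximal inequality, $\sup_se^{c_1s}|Z_s|^2\to0$ in probability on $\cT_\delta$.
\end{itemize}
By \eqref{Xi}, on $\cT_\delta$ we have $\Xi\to0$ in probability and $|\Xi|\le C\delta\mathcal Z$. So the integrand in \eqref{gir} is uniformly integrable when $\delta$ is small. Together with \eqref{detid}, this gives the formula with $P_\e=\tilde\PP(\cT_\delta)$.

Finally, the generator applied to $e^{\gamma_0\Lambda/\e}$ is bounded above by a constant in the tube. So for $|x-x_-(0)|\le r$,
\[
1-P_\e(x)\le(e^{Cr^2/\e}+Cm)\,e^{-c\delta^2/\e}\to0 .
\]
All constants used are uniform over compact families.
\end{proof}

Let $E_t$ be the event that $T>t$ and there is a visit in $[\lfloor t\rfloor-m,t]$.

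\begin{proposition}\label{law}
Let $0\le f\in C_c(\cO)$, and let $\cC\subset\cO$ be a compact neighbourhood of its support. Let $r$ be small and start from a visit at time $0$. Then, uniformly for $2m\le t\le n$,
\begin{multline*}
\E\big[(fe^{-U/\e})(t,X_t);E_t\big]\\
=(2\pi\e)^{-d/2}\int_{\R^d}\big[(fk_V+o(1)1_{\cC})\,e^{-(V+U)/\e}\big](t,x)\,dx+O(e^{-(S+\eta)/\e}).
\end{multline*}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a tube.} Let $\Psi$ be continuous on $\cC$, and let $\mu$ be the minimum of $V+\Psi$ on the slice of $\cC$ at time $t$. We split $E_t$ according to the last visit $\ell\le t$. There are at most $m+1$ choices.

Fix $v$ with $\max_{\cC}V<v<S$. By Lemma \ref{LD}(ii) and (F2), the paths which reach $\{V=v\}$ after $\ell$, or for which $t-\ell>L$, contribute at most $e^{-(\mu+\eta)/\e}$ to the expectation below. To the other paths we apply (F1), (F3) and Varadhan's lemma. This gives
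\begin{equation}\label{crude}
\E\big[e^{-\Psi(t,X_t)/\e};\,(t,X_t)\in\cC,\ E_t\big]\le e^{-(\mu-Cr^2-o(1))/\e}.
\end{equation}

Suppose now that $\mu$ is attained at a single point $z$. Let $\cT_\delta$ be the event that $X$ stays within $\delta$ of $\varphi_z$ on $[\lfloor t\rfloor-m,t]$. If $\cT_\delta$ fails, then one of two things happens.
\begin{itemize}
\item The path equal to $x_-$ before $\ell$ and to $X$ after $\ell$ is at distance at least $\delta/2$ from $\varphi_z$. By Lemma \ref{compact} and (F3), its action plus its final value of $\Psi$ is then at least $\mu+\eta$, provided $r$ is small.
\item We have $|X_s-x_-(s)|\geq\delta/2$ for some $s\in[\lfloor t\rfloor-m,\ell]$. By Lemma \ref{LD}(iii) and the Markov property at $\ell$, this multiplies the bound \eqref{crude} by $Cme^{-\eta/\e}$.
\end{itemize}
In both cases $\eta$ depends on $\delta$ but not on $r$. So, for small $r$, the complement of $\cT_\delta$ contributes at most $e^{-(\mu+\eta)/\e}$ to \eqref{crude}.

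\emph{Step 2: a Gaussian decomposition.} Put $\Psi_y=U+\frac12|x-y|^2$. Then
\begin{equation}\label{gauss}
e^{-U/\e}=(2\pi\e)^{-d/2}\int_{\R^d}e^{-\Psi_y/\e}\,dy .
\end{equation}
The function $V+U$ takes its minimum $S$ on $\cM$, so its Hessian is non-negative there. Let $(t,y)$ be within a small distance $\varrho$ of $\cM\cap\operatorname{supp}f$. Any minimiser of $V+\Psi_y$ then lies within $C\varrho$ of $y$, and there the Hessian of $V+\Psi_y$ is at least $\frac12$. So the minimiser is unique, non-degenerate and interior to $\cC$, and it depends continuously on $(t,y)$.

Apply Step 1, the Markov property at time $\lfloor t\rfloor-m$, and Lemma \ref{laplace}. By Lemma \ref{LD}(iii), with probability tending to one that time is a visit and precedes $T$. In that case $\cT_\delta$ implies $E_t$. Comparing the result with Laplace's method in $\R^d$, we obtain, uniformly for these $(t,y)$,
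\[
\E\big[(fe^{-\Psi_y/\e})(t,X_t);E_t\big]=(2\pi\e)^{-d/2}\int(fk_V+o(1)1_{\cC})\,e^{-(V+\Psi_y)/\e}\,dx .
\]

For all other $(t,y)$, and for $(t,x)\in\operatorname{supp}f$, we have $V+U+\frac14|x-y|^2\ge S+\eta$. So these $y$ contribute at most $Ce^{(V-S-\eta)/\e}$ to \eqref{gauss} on the support of $f$. By \eqref{crude} with $\Psi=-V$, their contribution to the expectation is $O(e^{-(S+\eta/2)/\e})$ for small $r$. The same bound holds for their contribution to the integral in the statement. Integrating over $y$ completes the proof.
\end{proof}

\section{Transition rates and the periodic measure}

Choose $0\le\psi\in C_c(\cO)$ such that
\begin{equation}\label{norm}
\int_\R\psi(t,\varphi(t))\,dt=1\qquad\text{for every instanton }\varphi .
\end{equation}
Such functions exist. Along an instanton in $\cO$, $U$ decreases from $S-v_0$ to $0$ at rate $\frac12|\nabla U|_a^2$. So one may take $\psi=\frac12\chi(U)|\nabla U|_a^2$, cut off away from $\cM$, where $0\le\chi\in C_c(0,S-v_0)$ has integral one. Define $\Gamma_\e$ by \eqref{rate}.

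\begin{theorem}\label{main}
Assume Conditions (1), (2) and (3). Uniformly for starting points $(s,x)$ in compact subsets of $\cB_-$, as $\e\to0$,
\[
\Gamma_\e\,\E_{s,x}(T-s)\to1,\qquad \PP_{s,x}\big(\Gamma_\e(T-s)>u\big)\to e^{-u}\quad(u\ge0).
\]
Moreover $c\,\e^{1/2}\le\Gamma_\e e^{S/\e}\le C\e^{-(d-1)/2}$.
\end{theorem}

\begin{proof}
\emph{Step 1: the Laplace integral.} Put $\Delta=V+U-S\ge0$. The upper bound on $\Gamma_\e$ is immediate. The lower bound holds because $\Delta\le C|x-\varphi(t)|^2$ near a piece of an instanton on which $\psi>0$.

By \eqref{HJ}, $\Delta$ is constant along the vector field
\begin{equation}\label{field}
\partial_t+\big(b+\tfrac12a\nabla(V-U)\big)\cdot\nabla .
\end{equation}
On $\cM$ this is the velocity of the instantons. Let $\cC\subset\cO$ be a compact neighbourhood of $\operatorname{supp}\psi$. By \eqref{norm}, every point of $\cC$ close to $\cM$ lies on an integral curve of bounded length along which $\int\psi\,dt\ge\frac12$. The flow has bounded Jacobians, so
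\begin{equation}\label{absorb}
\int_{\cC}e^{-\Delta/\e}\le C\int\psi\,e^{-\Delta/\e}+Ce^{-\eta/\e}.
\end{equation}

\emph{Step 2: a counting variable.} Start from a visit at time $0$. Let $T'$ be the minimum of $T$ and the first visit at or after time $n$. Let $\mathcal E=\{T'=T\}$. Define
\[
Y=\int_{2m}^n\psi(t,X_t)\,1_{E_t}\,1_{\{\text{no visit in }(t,T]\}}\,dt .
\]
By the Markov property, $\E Y=\int_{2m}^n\E[(\psi q)(t,X_t);E_t]\,dt$. Use \eqref{qsharp}, then Proposition \ref{law} with $f=\psi k_U$, and then \eqref{absorb}. This gives
\begin{equation}\label{EY}
\E Y=(1+o(1))\,n\Gamma_\e .
\end{equation}
Let $\ell$ be the last visit before $T$. The integrand of $Y$ vanishes unless $\ell\le t<\ell+m+1$. Also $\mathcal E=\{\ell<n\}$. Hence
\begin{equation}\label{Ybound}
0\le Y\le Cm\,1_{\mathcal E}.
\end{equation}

\emph{Step 3: each transition is counted once.} Fix $\kappa\in(0,\frac12)$. Choose $v<S$ with
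\[
v>\tfrac45S,\qquad v>\max_{\operatorname{supp}\psi}V,\qquad v+\min_{\operatorname{supp}\psi}U>S .
\]
Let $\theta$ be the first time after $\ell$ at which $V=v$. On $\mathcal E$ we have $|Y-1|\le\kappa$, unless one of the following happens:
\begin{itemize}
\item[(a)] $\theta>\ell+L$;
\item[(b)] the path meets $\operatorname{supp}\psi$ during $[\theta,T]$;
\item[(c)] $\theta\le\ell+L$ and $|\int_\ell^\theta\psi(t,X_t)\,dt-1|\ge\kappa$;
\item[(d)] $\ell<2m$ or $\ell>n-L$.
\end{itemize}
We fix the value of $\ell$, use the Markov property at that time, and show that each of (a), (b), (c) has probability at most $e^{-(S+\eta)/\e}$ when $r$ is small.

For (a) this is (F2). For (b), use Lemma \ref{LD}(ii) to reach the level $v$, and Lemma \ref{LD}(i) at the first return to $\operatorname{supp}\psi$.

For (c), use (F1) up to $\theta$ and Lemma \ref{LD}(i) at $\theta$. The exponent is at least the infimum of $I(\gamma)+U(\text{end of }\gamma)$ over paths from a visit to $\{V=v\}$ with $|\int\psi\,dt-1|\ge\kappa$. Suppose that this infimum did not stay above $S$ by a fixed amount as $r\to0$. By (F3) and Lemma \ref{compact}, a sequence of such paths would converge uniformly to a minimiser ending at a point of $\cM\cap\{V=v\}$. By Lemma \ref{regular}, this is the initial part of an instanton. The rest of the instanton lies in $\{V\ge v\}$, where $\psi=0$. So $\int\psi\,dt=1$ along the limit, which is a contradiction.

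By Lemma \ref{LD}(ii), the event $\mathcal E\cap$(d) has probability at most $e^{-3S/(4\e)}$. Summing over $\ell$, the exceptional part of $\mathcal E$ has probability at most
\[
3ne^{-(S+\eta)/\e}+e^{-3S/(4\e)}=o(n\Gamma_\e/m).
\]
Together with \eqref{EY} and \eqref{Ybound}, this gives for small $\e$
\begin{equation}\label{block}
|\PP(\mathcal E)-n\Gamma_\e|\le3\kappa\,n\Gamma_\e ,
\end{equation}
uniformly over the starting point at the visit.

\emph{Step 4: renewal.} By Lemma \ref{LD}(iii) and (iv), and the bound on second moments, $\E|T'-n|=o(n)$. If $\mathcal E$ fails, then $T'$ is a visit and we begin a new block there. Let $\nu$ be the number of blocks up to $T$. By \eqref{block}, $\nu$ lies stochastically between two geometric variables with parameters $(1\pm3\kappa)n\Gamma_\e$. These parameters tend to zero. Summing conditional expectations over the blocks gives $\E|T-n\nu|=o(n)\,\E\nu$.

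From a compact subset of $\cB_-$, a first visit precedes $T$ with probability tending to one. The mean time until this visit or $T$ is $o(n)$. These facts follow from Lemma \ref{LD}(i) and (iv). So both limits in the theorem hold up to errors $O(\kappa)$. Since $T$ and $\Gamma_\e$ do not depend on $r$ or $\kappa$, we may let $\kappa\to0$.
\end{proof}

\begin{theorem}\label{measure}
Assume Conditions (1) and (2), and Condition (3) for each of the two basins. Let $\Gamma^-_\e$ and $\Gamma^+_\e$ be the rates \eqref{rate} for leaving $\cB_-$ and $\cB_+$. Then, uniformly in $t$,
\[
\rho_t^\e\big(|x-x_\pm(t)|\le r_0\big)=(1+o(1))\,\frac{\Gamma_\e^\mp}{\Gamma_\e^-+\Gamma_\e^+}.
\]
\end{theorem}

\begin{proof}
Consider one block of Step 4 above. By Lemma \ref{LD}(iii) and $\E|T'-n|=o(n)$, the mean number of times in $t+\Z$ at which the process is outside $B_-$ is $o(n)$. So a passage from $B_-$ to $B_+$ has mean length $(1+o(1))/\Gamma^-_\e$, and the mean number of times in $t+\Z$ that it spends in $B_-$ is also $(1+o(1))/\Gamma^-_\e$. It spends no time in $B_+$ before its end. These estimates are uniform in the starting point, and the same holds with the signs exchanged.

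Now split a trajectory into successive passages. For fixed $\e$ their lengths have bounded second moments, by geometric ergodicity. The strong law for martingale differences shows that the long run fraction of times in $t+\Z$ spent in $B_\pm$ has the stated form. By the ergodic theorem, this fraction is the mass given by $\rho^\e_t$.
\end{proof}

We now evaluate \eqref{rate}. Along an instanton in $\cO$, put $N=\nabla^2(V+U)\ge0$. Write $\det'N$ for the product of its non-zero eigenvalues, an empty product being $1$. Invertibility of $N$ means that the unstable manifold of $(x_-,0)$ and the stable manifold of $(x_*,0)$ meet transversally. In the autonomous case $N\dot\varphi=0$.

\begin{corollary}\label{nondeg}
Assume Conditions (1), (2) and (3).
\begin{itemize}
\item[(i)] Suppose that there are finitely many instantons up to shifts by $\tau\Z$, and that $N$ is invertible along each. Then
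\[
\Gamma_\e=(1+o(1))\,\frac1\tau\sqrt{\frac\e{2\pi}}\;e^{-S/\e}\sum_\varphi\frac{k_Vk_U}{\sqrt{\det N}} .
\]
\item[(ii)] Suppose that the equation is autonomous, that there are finitely many instantons up to time shifts, and that $N$ has rank $d-1$ along each. Then
\[
\Gamma_\e=(1+o(1))\,\frac1{2\pi}\,e^{-S/\e}\sum_\varphi\frac{k_Vk_U\,|\dot\varphi|}{\sqrt{\det'N}} .
\]
\end{itemize}
Each summand is constant along the part of its instanton that lies in $\cO$.
\end{corollary}

\begin{proof}
Let $M=\nabla^2V$ and $K=\nabla^2U$. By \eqref{ric},
\[
\dot N=-(J+aM)^TN-N(J-aK).
\]
So $\Phi_1^TN\Phi_2$ is constant, where $\Phi_1$ and $\Phi_2$ are fundamental matrices of $J+aM$ and $J-aK$. In particular the rank of $N$ is constant. In case (i) we get $(\log\det N)^{\textstyle\cdot}=a:K-2F$.

In case (ii), $\dot\varphi$ solves both linear systems, and the adjugate of $N$ is $|\dot\varphi|^{-2}\det'N\;\dot\varphi\dot\varphi^T$. Taking adjugates shows that $|\dot\varphi|^{-2}\det'N$ has the same logarithmic derivative $a:K-2F$.

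Since $(\log k_V)^{\textstyle\cdot}=-F$ and $(\log k_U)^{\textstyle\cdot}=\frac12a:K$, the summands are constant. Now apply Laplace's method in \eqref{rate} and use \eqref{norm}. In case (i), apply it in $x$ for each $t$. In case (ii), take $\psi$ independent of $t$ and apply it in the $d-1$ directions normal to the instantons.
\end{proof}

Part (ii) needs no regularity of $V$ at the saddle. If some regularity is present, it takes the form conjectured in \cite{BR}.

\begin{corollary}\label{BRcor}
Assume Conditions (1), (2) and (3) for an autonomous equation. Suppose that there is one instanton $\varphi$ up to time shifts, and that $\nabla^2V(\varphi(t))$ tends to an invertible matrix $M_*$ as $t\to+\infty$. Let $\lambda_*$ be the positive eigenvalue of $\nabla b(x_*)$, and let $F$ be as in \eqref{Fdef}. Then
\[
\E T=(1+o(1))\,\frac{2\pi}{\lambda_*}\sqrt{\frac{|\det M_*|}{\det\nabla^2V(x_-)}}\;\exp\Big(\int_{-\infty}^{\infty}F(\varphi(t))\,dt\Big)\,e^{S/\e}.
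\]
\end{corollary}

\begin{proof}
Put $\nu=\nabla\zeta(\varphi(t))$, which tends to $\nu_*=\nabla\zeta(x_*)$. Then $N\to M_*+\nu_*\nu_*^T$. This limit has rank at least $d-1$, so Corollary \ref{nondeg}(ii) applies.

The function $s\mapsto\det(M_*+s\nu_*\nu_*^T)$ is affine and vanishes at $s=1$. So its value at $s=2$ is $-\det M_*$. Hence
\[
{\det}'N\;\frac{(\nu\cdot\dot\varphi)^2}{|\dot\varphi|^2}=\det(N+\nu\nu^T)\longrightarrow-\det M_*=|\det M_*| .
\]
By \eqref{zeq}, $\nu\cdot\dot\varphi=-\frac12|\nu|_a^2\,\zeta$ and $\frac12|\nu_*|_a^2=\lambda_*$. Since $|\zeta|k_U\to1$, we obtain
\[
\frac{k_U|\dot\varphi|}{\sqrt{\det'N}}\longrightarrow\frac{\lambda_*}{\sqrt{|\det M_*|}} .
\]
The summand in Corollary \ref{nondeg}(ii) is a positive constant. So
\[
k_V=\sqrt{\det\nabla^2V(x_-)}\,\exp\Big(-\int_{-\infty}^tF\,ds\Big)
\]
has a positive limit as $t\to+\infty$, and the formula follows from Theorem \ref{main}.
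\end{proof}

\section{Examples}

\begin{example}
Consider the model of \cite{BPSV} with a general forcing,
\begin{equation}\label{benzi}
dX_t=\big(X_t-X_t^3+h(t)\big)\,dt+\sqrt\e\,dW_t ,
\end{equation}
where $h$ is smooth and periodic, and $\max|h|<2/(3\sqrt3)$. This includes the forcing $0.12\cos(0.001t)$ considered in \cite{FLZ}. No modification of the cubic term is needed.

The half-lines $\{\pm x>1/\sqrt3\}$ are forward invariant for the noiseless equation, and $\partial_xb<0$ on them. The interval between them is backward invariant, and $\partial_xb>0$ on it. So there are exactly three periodic solutions $x_-<x_*<x_+$, and all are hyperbolic. The common boundary of the two basins is $x_*$. Conditions (1)--(3) therefore hold for both basins, and Theorems \ref{main} and \ref{measure} apply with no further hypothesis.

If $h$ is real analytic, then so are the invariant manifolds, and hence so are $V$ and $U$ in $\cO$. In flow-box coordinates for \eqref{field}, $\Delta$ is an analytic function of one variable. Either it vanishes on an interval, or it has finitely many zeros, each of finite even order. So there is a constant $c>0$ such that
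\[
\E T=(c+o(1))\,\e^{-\alpha}e^{S/\e},\qquad \alpha\in\{0\}\cup\{\tfrac12,\tfrac14,\tfrac16,\dots\}.
\]
\end{example}

\begin{example}
Take $h=A\cos\omega t$ in \eqref{benzi}, with $\omega>0$ fixed. For $A=0$ we have $S=\frac12$. The instantons are the shifts of $\varphi_0(u)=-(1+e^{2u})^{-1/2}$, with momentum $2\dot\varphi_0$. We find $F=0$, $k_V=2$ and $k_U|\dot\varphi_0|=1/\sqrt2$. So Corollary \ref{nondeg}(ii) gives Kramers' rate $\frac{\sqrt2}{2\pi}e^{-1/(2\e)}$.

The proofs of Lemmas \ref{zeta} and \ref{regular} allow a parameter. So near $A=0$, and for $x$ near a fixed $x_0<0$ close to $0$, the functions $V$ and $U$ are smooth in $(A,t,x)$, and $k_V$ and $k_U$ are continuous. The first variation of the action gives, in $C^2$,
\[
V+U=\frac12-2A\int_\R\dot\varphi_0(u)\cos\big(\omega(u+t-\varphi_0^{-1}(x))\big)\,du+O(A^2).
\]
The integral is a sinusoid in $t-\varphi_0^{-1}(x)$. By Euler's beta integral, its amplitude is
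\[
\chi=\Big|\int_\R\dot\varphi_0(u)e^{i\omega u}\,du\Big|=\sqrt{\frac{\pi\omega}{\sinh\pi\omega}}>0 .
\]
So for small $A>0$, the function $V+U$ has exactly one minimum per period on the line $x=x_0$, and this minimum is non-degenerate. Every instanton crosses the line at such a minimum. Hence there is one instanton up to shifts by $\tau\Z$, and at the crossing
\[
N=\frac{2A\chi\omega^2}{\dot\varphi_0^{\,2}}+O(A^2)>0 .
\]
By Corollary \ref{nondeg}(i), for each fixed small $A>0$,
\[
\E T=(C_A+o(1))\,\e^{-1/2}e^{S_A/\e}\qquad(\e\to0).
\]
As $A\to0$, the constants satisfy
\[
S_A=\tfrac12-2A\chi+O(A^2),\qquad C_A\sim\sqrt{8\pi^3A\chi}.
\]
This agrees with the formal weak forcing theory of \cite{SDG}. Thus an arbitrarily small periodic forcing changes the power of $\e$ in Kramers' law.
\end{example}

\end{document}
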